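\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setenumerate{label=(\roman*)}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{notation*}{Notation}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title{The entropy threshold for Ornstein theory\\ in the finitary category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rudolph asked, and Smorodinsky conjectured, that every finitary factor of an i.i.d.\ process is finitarily isomorphic to an i.i.d.\ process. Gabor found a counterexample. We show that the conjecture is true whenever the tail of the coding radius decays at an exponential rate $c$ greater than twice the entropy of the factor, and that the constant two is optimal. In particular it is true for all codings with superexponential tails. For an arbitrary rate $c>0$ we obtain a finitary version of Sinai's factor theorem up to entropy $c/2$, which is optimal as well. Finally, we construct a process that is finitarily weakly isomorphic, but not finitarily isomorphic, to an i.i.d.\ process.
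\end{abstract}

\section{Introduction}

By a process we mean a stationary sequence $X=(X_i)_{i\in\ZZ}$ of random variables, taking finitely many values unless we say otherwise. We write $S$ for the shift and $h(X)$ for the entropy, in natural logarithms. Let $\xi$ be a process with values in any standard Borel space. Then $X$ is a \emph{finitary factor} of $\xi$ if $X_i=\phi(S^i\xi)$ for a measurable $\phi$, and there is an a.s.\ finite \emph{coding radius} $R=R(\xi)$ such that, for every $n$, the block $(\xi_{-n},\dots,\xi_n)$ determines whether $R\le n$ and, if so, the value of $X_0$. We then also say that $\xi$ finitarily factors onto any process with the law of $X$. An invertible finitary factor map with a finitary inverse is a \emph{finitary isomorphism}, and a process is \emph{finitarily Bernoulli} if it is finitarily isomorphic to an i.i.d.\ process.

We say that $X$ \emph{has rate $c$} if it is a finitary factor of some i.i.d.\ process $\xi$, called the source, and for some constant $C$
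\[
\PP(R>n)\le Ce^{-cn}\qquad(n\ge0).
\]
No restriction is placed on $C$, or on the alphabet or the entropy of the source.

Ornstein proved that factors of Bernoulli shifts are Bernoulli \cite{Or}. After Keane and Smorodinsky had shown that i.i.d.\ processes of equal entropy are finitarily isomorphic \cite{KS}, Rudolph \cite{Ru1} asked whether every finitary factor of an i.i.d.\ process is finitarily Bernoulli. Smorodinsky \cite{Sm} proved this for finitely dependent processes, hence for codings of bounded radius, and conjectured it in general. It is known for mixing countable-state Markov chains with exponential return times (Rudolph \cite{Ru2}; see Spinka \cite{Sp} for a direct proof), and the finitary maps with a finitarily Bernoulli image are dense (Shea \cite{Sh}). Meyerovitch and Spinka \cite{MS} showed that every finitary factor of an i.i.d.\ process becomes finitarily Bernoulli when it is joined with a suitable process of arbitrarily small entropy. The conjecture itself was refuted by Gabor \cite{Ga}, with a coding whose radius has an exponential tail.

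This leaves the question of where, between bounded radius and exponential tails, the conjecture breaks down. Our main theorem locates the transition at a finite rate, which depends only on the entropy of the factor.

\begin{thm}\label{thm:main}
A process $X$ that has rate $c>2h(X)$ is finitarily Bernoulli.
\end{thm}

Thus the conjecture holds for every coding whose radius has a superexponential tail. Nothing is assumed about the law of $X$: it need not have a renewal state, continuous conditional probabilities, or any lower bound on the probabilities of its words. The theorem also says something about every process of positive rate $c$. For instance, if its alphabet is $A$, then $(X_{ki})_{i\in\ZZ}$ has rate $kc$, so it is finitarily Bernoulli as soon as $kc>2\log|A|$.

Gabor showed that Sinai's factor theorem \cite{Si} fails in the finitary category too, and he asked whether there is a finitary factor of an i.i.d.\ process that has no nontrivial i.i.d.\ finitary factor \cite[Open Problem (i)]{Ga}. For codings with exponential tails there is none, and Sinai's theorem survives in an explicit range.

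\begin{thm}\label{thm:sinai}
A process $X$ that has rate $c>0$ finitarily factors onto every i.i.d.\ process $Y$ with $h(Y)\le h(X)$ and $h(Y)<c/2$.
\end{thm}

A modification of Gabor's example shows that both theorems are sharp at every value of the entropy. We do not settle the borderline cases $c=2h(X)$ and $h(Y)=c/2$.

\begin{thm}\label{thm:sharp}
Whenever $0<c<2h$, there is a process of entropy $h$ and rate $c$ which has no i.i.d.\ finitary factor of entropy greater than $c/2$. In particular, it is not finitarily Bernoulli.
\end{thm}

In Gabor's example and in Theorem \ref{thm:sharp}, what prevents an isomorphism is the lack of i.i.d.\ factors of large entropy. One might hope to repair the conjecture by assuming that such factors exist. Our last theorem shows that this does not work.

\begin{thm}\label{thm:weak}
There are a process $X$ and an i.i.d.\ process $Y$, each of which finitarily factors onto the other, such that $X$ is not finitarily Bernoulli.
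\end{thm}

The threshold has a simple explanation. A coding window of radius $n$ has probability about $e^{-cn}$ and spans $2n$ symbols, and a typical word of that length has probability about $e^{-2h(X)n}$. So if $c>2h(X)$, long windows remain unlikely even after conditioning on typical words. Atypical words may still reveal arbitrary information about distant coordinates, and we arrange never to condition on them. This yields a strong form of approximate independence (Section \ref{sec:est}). We then build the isomorphism from couplings that tolerate small multiplicative errors in their marginals (Section \ref{sec:iso}).

The architecture of markers, nested blocks and alternating steps is that of Keane and Smorodinsky \cite{KS}. So is the passage through an intermediate process with the same markers \cite{KS,KS2}, which is also used in \cite{Sp}. Our robust couplings take the place of their societies and marriage lemma, which rest on exact independence. The exchange argument in Lemma \ref{lem:mix} is in the spirit of disagreement percolation \cite{vdB}.

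\begin{notation*}
Intervals are intervals of integers, and $x_m^n=(x_m,\dots,x_n)$. The \emph{window} of a site $i$ is $[i-R_i,i+R_i]$, where $R_i=R(S^i\xi)$. The site is \emph{read in} an interval $J$ if its window is contained in $J$. The source on $J$ determines which sites are read in $J$, and the values of $X$ at those sites. We write $x=e^{\pm\delta}y$ for $e^{-\delta}y\le x\le e^{\delta}y$. By Vitali's lemma we mean that every finite family of intervals has a disjoint subfamily whose total length is at least a third of the length of the union.
\end{notation*}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:sinai}}

We need markers whose positions say nothing directly about the long stretches between them. Given a $\{0,1\}$-valued process $M$ and an integer $\ell$, define a nondecreasing random map of $\ZZ$ by
\[
T(t)=t+2\ell+1+M_t .
\]

\begin{lem}\label{lem:orbit}
Let $M$ be nonconstant and of positive rate, and let $\ell$ be large. Almost surely $T$ has exactly one bi-infinite orbit, and its indicator $W=W(M,\ell)$ is a finitary factor of $M$. Every forward orbit eventually joins this orbit, and on any fixed interval the orbit started at $-N$ agrees with it for all large $N$.
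\end{lem}

\begin{proof}
For $n\ge s+2\ell+1$, let $\Lambda(s,n)$ be the set of first points beyond $n$ of the orbits started in $[s,s+2\ell+1]$. It is determined by $M_s^n$. Every orbit started to the left of $s$ visits $[s,s+2\ell+1]$, so $\Lambda(s,n)$ can only shrink as $s$ decreases. Its size cannot grow with $n$. Let $k$ be the least value that $|\Lambda(s,n)|$ takes with positive probability, over all $s$ and $n$. By ergodicity, a.s.\ $\Lambda(s,n)$ is a set $\Lambda(n)$ of size $k$ for all sufficiently negative $s$. Hence $T$ has exactly $k$ bi-infinite orbits, they are disjoint, and $\Lambda(n)$ consists of their first points beyond $n$. If $k=1$ all the assertions follow, since words $M_s^n$ with $|\Lambda(s,n)|=1$ then occur arbitrarily far to the left and to the right.

Suppose $k\ge2$. By monotonicity any two of the orbits interlace, so among any two consecutive gaps of their union, one has length $d\le\ell+1$. If its endpoints are $t$ and $t+d$, both belong to $\Lambda(n)$ for $t-\ell\le n\le t-\ell/2$. Such $n$ have density at least $1/5$. So with probability at least $1/5$, the set $\Lambda(0)$ contains points $t\ge\ell/2$ and $t+d$ with $1\le d\le\ell+1$. With probability at least $9/10$, no window of a site $i\le0$ reaches $\ell/4$. Hence there are $s,t,d$ as above and an event of positive probability, determined by the source to the left of $\ell/4$, on which $\Lambda(s,0)$ has $k$ points, including $t$ and $t+d$.

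There is an $r$, independent of $\ell$, such that for every $e\ge1$
\[
\PP(M_0=1,\ M_e=0,\ R_0\le r,\ R_e\le r)>0.
\]
For large $e$ this follows from independence. For each of the remaining $e$ we have $\PP(M_0=1,M_e=0)>0$, since otherwise $M$ would be periodic. Put $t_j=t+j(2\ell+2)$. For $0\le j<d$, require that $M=1$ at $t_j$ and $M=0$ at $t_j+d-j$, with radii at most $r$. For large $\ell$, these requirements involve disjoint parts of the source, all to the right of $\ell/4$. They make the orbits of $t$ and $t+d$ meet after $d$ steps. Thus $|\Lambda(s,n)|<k$ with positive probability for some $n$, a contradiction.
\end{proof}

The main work is the following splitting, proved in Sections \ref{sec:est} and \ref{sec:iso}. Recall that a nonconstant factor of an i.i.d.\ process is mixing and has positive entropy.

\begin{prop}\label{prop:split}
Let $X$ have rate $c>2h(X)$, and let $M_i\in\{0,1\}$ be a fixed nonconstant function of $X_i$. For every large $\ell$ there is a number $h_0<h(X)$, depending only on $\ell$ and the law of $M$, with the following property. If $Y$ is an i.i.d.\ process of entropy $h(X)-h_0$, independent of $W=W(M,\ell)$, then $X$ is finitarily isomorphic to $(W,Y)$.
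\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $h=h(X)>0$. Let $M$ be the indicator process of the occurrences of a word whose probability is positive but so small that $h(M)<h$. Passing to a block factor preserves the rate, so we may replace $X$ by $(X,M)$. Take independent i.i.d.\ processes $V$ and $V'$, independent of $X$, with entropies $h-h(M)$ and $h(M)$. The three processes
\[
X,\qquad (M,V),\qquad (V',V)
\]
all have entropy $h$ and rate $c$. Apply Proposition \ref{prop:split} to the first two, with the same $M$ and $\ell$. They are finitarily isomorphic to the same process, hence to each other. Now let $M'_i\in\{0,1\}$ be a nonconstant function of $V_i$, and apply the proposition in the same way to the last two, with $M'$ in place of $M$. It follows that $X$ is finitarily isomorphic to the i.i.d.\ process $(V',V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sinai}]
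Again assume $h(X)>0$. List the words of length $k$ as $u_1,\dots,u_N$. Let $X^{(j)}_i=X_i$ if $X_i^{i+k-1}\in\{u_1,\dots,u_j\}$, and let $X^{(j)}_i=*$ otherwise. Then $X^{(0)}$ is constant and $X^{(N)}=X$. Consecutive processes in this list differ at the origin with a probability that tends to zero uniformly as $k\to\infty$, so by Fano's inequality their entropies are uniformly close. Hence, for large $k$, one of them satisfies $h(Y)\le h(X^{(j)})<c/2$. It has rate $c$, so it is finitarily Bernoulli by Theorem \ref{thm:main}. By \cite{KS} it is finitarily isomorphic to the product of $Y$ with an i.i.d.\ process, possibly a trivial one.
\end{proof}

\section{Proof of Proposition \ref{prop:split}: the estimates}\label{sec:est}

Fix $X$ and $M$ as in the proposition. Let $A$ be the alphabet of $X$, put $h=h(X)$, and fix $a$ with
\[
h<a<c/2 .
\]
Choose $K_0$ so that $\PP(M_0=b)\ge2/K_0$ for $b=0,1$. A constant $K\ge8K_0^3$, independent of $\ell$, will be chosen in Lemma \ref{lem:words}. All statements are for $\ell$ sufficiently large in terms of these constants.

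The \emph{core} of an interval $I$ with $|I|\ge2\ell+1$ is obtained by removing $\ell$ sites from each end. An \emph{item} on $I$ is a nonempty set $E$ of words on the core, which we identify with the event that $X$ spells one of them. For a subinterval $J\subset I$, possibly empty, put
\begin{align*}
L(E)&=\PP(E\text{ holds, and every core site is read in }I),\\
U(E,J)&=\PP(\text{some word of }E\text{ agrees with }X\text{ at all core sites read in }J),
\end{align*}
and $U(E)=U(E,I)$. The first event is determined by the source on $I$ and implies $E$. The second is determined by the source on $J$ and is implied by $E$. Note that $L$ is additive over disjoint items on $I$.

Suppose that a site $i\in J$, at distance $d$ from the nearer endpoint of $J$, is not read in $J$. Then $R_i>d$, and this event is determined by the source on the first or the last $2d+1$ sites of $J$. Let $J_d'$ and $J_d''$ be what remains of $J$ after removing these two segments, respectively. By independence, for every $r$,
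\begin{equation}\label{eq:rec}
U(E,J)\le U_r(E,J)+\sum_{d\ge r}Ce^{-cd}\bigl(U(E,J_d')+U(E,J_d'')\bigr).
\end{equation}
The sum is over $2d+1\le|J|$. Here $U_r(E,J)$ is the probability that the event defining $U(E,J)$ holds and that all sites of $J$ at distance at least $r$ from both endpoints are read in $J$. In particular $U_\ell(E,I)=L(E)$.

We call an item \emph{tame} if
\[
L(E)\ge e^{-a|I|}\qquad\text{and}\qquad U(E,J)\le Ke^{a|I\setminus J|}L(E)\quad\text{for all subintervals }J\subset I .
\]
The basic example is a \emph{cell}: the item $\{M_t=b\}$ on $[t-\ell,t+\ell+b]$. We call $t$ its \emph{test site} and $b$ its \emph{outcome}. A cell has $L\ge1/K_0$, so it is tame. The cells along an orbit of $T$ occupy consecutive intervals.

A \emph{string} is a finite sequence $E_1\cdots E_n$ of tame items on consecutive intervals. We regard it also as the item $E_1\cap\dots\cap E_n$ on the union of these intervals. Its \emph{boundaries} are the points of $\ZZ+\frac12$ at which one of the intervals begins or ends. The empty string has $L=U=1$. If a string $E$ is cut into consecutive substrings $F_1,\dots,F_k$, then by independence $\prod L(F_i)\le\PP(E)\le\prod U(F_i)$.

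\begin{lem}\label{lem:string}
Every string $E$ on $I$ satisfies $U(E)\le2L(E)$, and for every subinterval $J\subset I$,
\begin{equation}\label{eq:delete}
U(E,J)\le2K^2e^{a|I\setminus J|}\PP(E).
\end{equation}
\end{lem}

\begin{proof}
We use induction on the number of items. Let $J\ne I$, and let $F$ be the substring of items whose intervals are contained in $J$. By induction $U(F)\le2L(F)$. At most two other items $E_j$ meet $J$, and for them $U(E_j,J\cap I_j)\le Ke^{a|I_j\setminus J|}L(E_j)$. The remaining items satisfy $1\le e^{a|I_j|}L(E_j)$. Multiplying these inequalities gives \eqref{eq:delete} for $J\ne I$. Now \eqref{eq:rec} with $r=\ell$ gives
\[
U(E)\le L(E)+4CK^2\sum_{d\ge\ell}e^{-cd+a(2d+1)}\,\PP(E)\le L(E)+\tfrac12U(E),
\]
because $c>2a$ and $\ell$ is large. So $U(E)\le2L(E)$, which also implies \eqref{eq:delete} for $J=I$.
\end{proof}

Thus $L(E)\le\PP(E)\le2L(E)$ for every string, and for a string cut into $k$ substrings,
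\begin{equation}\label{eq:quasi}
\prod_{i=1}^kL(F_i)\le\PP(F_1\cdots F_k)\le2^k\prod_{i=1}^kL(F_i).
\end{equation}

\begin{lem}\label{lem:cond}
Let $E$ be a string, and let $G$ be an event determined by the source on an interval $\Delta$.
\begin{enumerate}
\item If $\Delta$ contains a site next to a boundary of $E$, then $\PP(G\mid E)\le16K^4e^{a|\Delta|}\PP(G)$.
\item If $\Delta$ is covered by $n$ consecutive items of $E$ which are cells, then $\PP(G\mid E)\le4K_0^n\,\PP(G)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), cut $E$ at that boundary into strings $F,F'$ on intervals $I,I'$. Both $I\setminus\Delta$ and $I'\setminus\Delta$ are intervals, and
\[
\PP(G\cap E)\le\PP(G)\,U(F,I\setminus\Delta)\,U(F',I'\setminus\Delta).
\]
Apply \eqref{eq:delete} and $\PP(F)\PP(F')\le4\PP(E)$. For (ii), let $F,F'$ be the substrings on the two sides of the $n$ cells. Then $\PP(G\cap E)\le4\PP(G)L(F)L(F')$, while $\PP(E)\ge K_0^{-n}L(F)L(F')$.
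\end{proof}

The next lemma is the approximate independence on which the construction rests.

\begin{lem}\label{lem:mix}
There is a sequence $\epsilon_m\to0$ with the following property. Let $Z$ be a string of $m$ cells, with $m$ large. Let $F_1,F_2$ be strings ending just before $Z$, and let $F_1',F_2'$ be strings starting just after it, any of them possibly empty. Then
\[
\PP(F_1ZF_1')\,\PP(F_2ZF_2')=e^{\pm\epsilon_m}\,\PP(F_1ZF_2')\,\PP(F_2ZF_1').
\]
\end{lem}

\begin{proof}
Call a site relevant if it is a test site of $Z$ or lies outside the interval of $Z$. Take two independent copies of the source. Call a boundary between two cells of $Z$ a \emph{cut} if, in both copies, no window of a relevant site crosses it. When there is a cut, exchange the two copies to the right of the leftmost one. This does not change the leftmost cut, so it preserves the measure, and it maps $F_1ZF_1'\times F_2ZF_2'$ into $F_1ZF_2'\times F_2ZF_1'$. By symmetry, it is therefore enough to show that, given $F_1ZF_1'\times F_2ZF_2'$, the probability that there is no cut tends to zero with $m$, uniformly in the strings.

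We look only at the \emph{middle} boundaries, those with at least $m/3$ cells of $Z$ on each side. There are at least $m/4$ of them. Put $r=\lfloor m\ell/4\rfloor$.

Suppose that the window of a site $i$ has radius greater than $r$ and crosses a middle boundary $\beta$. Then $R_i>d$, where $d=\max(r,|i-\beta|-\frac12)$. The interval $[i-d,i+d]$ contains a site next to $\beta$. By Lemma \ref{lem:cond}(i), the conditional probability of $R_i>d$ is at most $16K^4Ce^{a}e^{-(c-2a)d}$. The sum of these bounds over $i$, $\beta$ and the two copies tends to zero with $m$.

A window of radius at most $r$ that crosses a middle boundary lies inside the interval of $Z$. So it remains to consider the event $G$ that every middle boundary is crossed, in one of the copies, by the window of a test site that is read in the interval of $Z$. By Lemma \ref{lem:cond}(ii), applied to each copy, its conditional probability is at most $16K_0^{2m}\PP(G)$.

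Number the cells from $1$ to $m$, and give each boundary the number of the cell on its left. Let $G_{k,j}$ be the event that the $k$th test site has radius greater than $(2j-1)\ell$ in one of the copies. For $j\ge1$ it has probability at most $2Ce^{-cj\ell}$. Events $G_{k,j}$ with disjoint intervals $[k-j,k+j]$ are independent. If the window of the $k$th test site crosses boundary $k'$, then $G_{k,j}$ holds for some $j\ge1$ with $k'\in[k-j,k+j]$. So on $G$, Vitali's lemma provides disjoint intervals $[k-j,k+j]$ for which $G_{k,j}$ holds and $\sum j\ge m/36$. Summing over such families,
\[
\PP(G)\le e^{-c\ell m/72}\Bigl(1+\sum_{j\ge1}2Ce^{-cj\ell/2}\Bigr)^m\le\bigl(2e^{-c\ell/72}\bigr)^m .
\]
For large $\ell$ this gives $K_0^{2m}\PP(G)\to0$.
\end{proof}

Let $Z,Z'$ be strings of $m$ cells, and let $E,E'$ be strings on the interval between them. Two applications of the lemma give, for all strings $F$ and $F'$,
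\begin{equation}\label{eq:ratio}
\frac{\PP(FZEZ'F')}{\PP(FZE'Z'F')}=e^{\pm2\epsilon_m}\,\frac{\PP(ZEZ')}{\PP(ZE'Z')}.
\end{equation}
The remaining three lemmas supply tame items.

\begin{lem}\label{lem:sub}
Let $E$ be a string on $I$ of at least two items, which begins and ends with cells. Every item $E'\subset E$ on $I$ with $L(E')\ge L(E)/2$ is tame.
\end{lem}

\begin{proof}
We have $U(E',J)\le U(E,J)$ and $L(E')\ge\PP(E)/4$. Using $L\ge1/K_0$ for the first cell and tameness for the other items, $\PP(E)\ge K_0^{-1}e^{a(2\ell+1)}e^{-a|I|}\ge4e^{-a|I|}$. This is the first condition.

If $J$ contains the interval of the string $F$ obtained by deleting both end cells, then
\[
U(E,J)\le2L(F)\le2K_0^2\,\PP(E)\le KL(E').
\]
Otherwise $J$ misses one of the end cells entirely. Let $F$ be obtained by deleting that cell. Then $\PP(F)\le2K_0\PP(E)$, and \eqref{eq:delete} for $F$ gives
\[
U(E,J)\le16K^2K_0\,e^{-a(2\ell+1)}e^{a|I\setminus J|}L(E')\le Ke^{a|I\setminus J|}L(E').\qedhere
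\]
\end{proof}

\begin{lem}\label{lem:probe}
Suppose that the items of a string $E$ on $I$ include $N$ disjoint pairs of adjacent cells. Then every word on the core of $I$ has conditional probability at most $(1-\frac14K_0^{-3})^N$ given $E$. More precisely, this bound holds for any prescribed values of $M$ at the $N$ sites $t+\ell$, where $t$ runs over the first test sites of the pairs.
\end{lem}

\begin{proof}
Merge one of the pairs into a single item $E'$, and add to it the condition $M_{t+\ell}=b$. This item prescribes $M$ at three sites at mutual distances at least $\ell$. So for large $\ell$ we have $L(E')\ge K_0^{-3}$, and $E'$ is tame. If $F,F'$ are the substrings on its two sides, then
\[
\PP(FE'F')\ge K_0^{-3}L(F)L(F')\qquad\text{and}\qquad\PP(E)\le4L(F)L(F').
\]
Hence each of the two values of $b$ has conditional probability at most $1-\frac14K_0^{-3}$. Since $FE'F'$ is again a string, we can repeat this for each pair.
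\end{proof}

A word on the core of $I$ is called tame if the item consisting of that word alone is tame.

\begin{lem}\label{lem:words}
The constant $K$ can be chosen so that the following holds for all large $\ell$. Let $\Theta$ be a string of cells, and let $I$ be the union of some consecutive cells of $\Theta$. Given $\Theta$, the word spelled by $X$ on the core of $I$ is tame with probability at least $9/10$.
\end{lem}

\begin{proof}
The constants $C_1,\gamma,j_0,K_1,r$ below depend on neither $K$ nor $\ell$.

\emph{Step 1: a large deviation bound} (compare \cite{MaS}). Fix $h<a_0<a_1<a$ and a small $\delta>0$. By the Shannon--McMillan theorem there are a large $k$, a set $\mathcal S$ of at most $e^{a_0k}$ words of length $k$, and an $r_0$, such that with probability greater than $1-\delta$ we have $X_1^k\in\mathcal S$ and $R_1,\dots,R_k\le r_0$. Cut $[1,j]$ into consecutive pieces of length $k$ and a remainder. Let $\mathcal T_j$ be the set of words of length $j$ in which at most $3\delta j/k$ pieces lie outside $\mathcal S$. If $\delta$ is small and $k$ is large, then
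\[
|\mathcal T_j|\le2^{j/k}e^{a_0j}|A|^{3\delta j+k}\le C_1e^{a_1j}.
\]
For the pieces at distance more than $r_0$ from the ends, the events just described are finitely dependent and determined by $\xi_1^j$. So by Hoeffding's inequality, $X_1^j\in\mathcal T_j$ outside an event which is determined by $\xi_1^j$ and has probability at most $C_1e^{-\gamma j}$, for some $\gamma>0$.

An interval of length $j$ meets at most $j/2\ell+2$ cells. For large $\ell$ we have $K_0^{1/2\ell}\le e^{\gamma/2}$. Hence, by Lemma \ref{lem:cond}(ii), there is a $j_0$ such that, with conditional probability at least $0.99$, all prefixes and suffixes of the core word of lengths $j\ge j_0$ lie in $\mathcal T_j$. Redefine $\mathcal T_j=A^j$ for $0\le j<j_0$, and enlarge $C_1$ accordingly. By Lemma \ref{lem:cond}(i), also with conditional probability at least $0.99$, every core site is read in $I$.

\emph{Step 2: most words are regular.} Call a word $w$ on the core \emph{regular} if, for all $j,j'\ge0$ with $j+j'\le|w|$, the word $w_{j,j'}$ obtained by deleting its first $j$ and last $j'$ letters satisfies
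\begin{equation}\label{eq:regular}
\PP(w_{j,j'})\le K_1e^{a(j+j')}L(w).
\end{equation}
Let $\Theta_I$ be the substring of $\Theta$ on $I$, and consider only words $w\subset\Theta_I$. Splitting off the two substrings outside $I$, we get
\[
\PP(w\text{ occurs and every core site is read in }I\mid\Theta)\le4L(w)/L(\Theta_I).
\]
Fix $j,j'$. The possible words $w_{j,j'}$ satisfy all but at most $(j+j')/2\ell+2$ of the tests of $\Theta_I$, and the tests they satisfy form a substring. By \eqref{eq:quasi}, their total probability is at most $4K_0^{(j+j')/2\ell+2}L(\Theta_I)$. Each of them has at most $C_1^2e^{a_1(j+j')}$ extensions with prefix in $\mathcal T_j$ and suffix in $\mathcal T_{j'}$. For large $\ell$ we have $K_0^{1/2\ell}\le e^{(a-a_1)/2}$. So the conditional probability that both events of Step 1 hold and the core word is not regular is at most
\[
\frac{16C_1^2K_0^2}{K_1}\sum_{j,j'\ge0}e^{-(a-a_1)(j+j')/2}.
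\]
Choose $K_1$ to make this at most $0.01$.

\emph{Step 3: regular words are tame.} Taking $j+j'=|w|$ in \eqref{eq:regular} gives $L(w)\ge K_1^{-1}e^{-a(|I|-2\ell)}\ge e^{-a|I|}$. Choose $r$ with $2C\sum_{d\ge r}e^{-cd+a(2d+1)}\le\frac12$. By \eqref{eq:regular},
\[
U_r(w,J)\le K_1e^{2ar}e^{a|I\setminus J|}L(w).
\]
Induction on $|J|$, using \eqref{eq:rec}, now gives $U(w,J)\le2K_1e^{2ar}e^{a|I\setminus J|}L(w)$. So we may take $K=\max(8K_0^3,\,2K_1e^{2ar})$.
\end{proof}

\section{Proof of Proposition \ref{prop:split}: the isomorphism}\label{sec:iso}

Fix $\ell$ so large that Lemma \ref{lem:orbit} and the results of Section \ref{sec:est} hold, and that $(\log K_0)/(2\ell+1)<h$. The cells of the bi-infinite orbit tile $\ZZ$, and they and their outcomes can be read from $W$.

Let $f(s,t)=-\log\PP(\Theta)$, evaluated at the string $\Theta$ of those cells of this orbit whose test sites lie in $[s,t)$. By \eqref{eq:quasi}, $f$ is additive up to an error of $\log4$. By Kingman's theorem, a.s.
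\begin{equation}\label{eq:h0}
\frac{f(s,t)}{t-s}\to h_0\qquad\text{as }t-s\to\infty\text{ with }s\le0\le t .
\end{equation}
The constant $h_0$ depends only on $\ell$ and the law of $M$, and $h_0\le(\log K_0)/(2\ell+1)<h$. Along the same intervals, a.s.
\begin{equation}\label{eq:smb}
-\frac{\log\PP(X_s^t)}{t-s}\to h .
\end{equation}
Indeed, $-\log\PP(X_s^t)=\sum_{i=s}^tg_{i-s}(S^iX)$, where the functions $g_k=-\log\PP(X_0\mid X_{-k}^{-1})$ converge a.s.\ and have an integrable majorant, so Breiman's proof of the Shannon--McMillan--Breiman theorem applies.

Let $Y$ be an i.i.d.\ process of entropy $h_*=h-h_0>0$, with alphabet $B$ and law $\nu$. We may assume that all letters have positive probability. We will impose relations between $X$ and $Y$ on longer and longer blocks, and show that some joining satisfies all of them.

Let $P,Q$ be strictly positive probability vectors on finite sets $\mathcal U,\mathcal V$. A relation $\Gamma\subset\mathcal U\times\mathcal V$ is \emph{$\delta$-robust} for $(P,Q)$ if any two probability vectors $P'=e^{\pm\delta}P$ and $Q'=e^{\pm\delta}Q$ have a coupling supported on $\Gamma$. Robustness is preserved if the points of $\mathcal U$ or $\mathcal V$ are subdivided and $\Gamma$ is pulled back. The next lemma makes a robust relation single-valued on a fixed proportion of a fine subdivision. Put $\theta=1/256$.

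\begin{lem}\label{lem:round}
Let $\Gamma$ be $\delta$-robust for $(P,Q)$, where $\delta\le1/4$, and put $\eta=\theta\delta/10$. Let each $u\in\mathcal U$ be divided into finitely many pieces, which share its mass. Let $\mathcal W$ be a set of pieces and $\mathcal V_0$ a subset of $\mathcal V$, each of mass at least $4/5$. Suppose that
\[
P(w)\le\rho P(u)\quad\text{and}\quad P(w)\le\rho Q(v)\qquad\text{for }w\in\mathcal W,\ w\subset u,\ v\in\mathcal V_0,
\]
and that $2(|\mathcal U|+|\mathcal V|)e^{-\eta^2/\rho}<1$. Then there are $\mathcal G\subset\mathcal W$ and $\psi:\mathcal G\to\mathcal V$ such that:
\begin{enumerate}
\item $P(\mathcal G)\ge\theta/2$, and $P(\mathcal G\cap u)\le2\theta P(u)$ for every $u$;
\item $(u,\psi(w))\in\Gamma$ whenever $w\in\mathcal G$ and $w\subset u$;
\item on the partition into the pieces $w\in\mathcal G$ and the remainders $u\setminus\mathcal G$, the relation consisting of the pairs $(w,\psi(w))$ and the pairs $(u\setminus\mathcal G,v)$ with $(u,v)\in\Gamma$ is $(\delta/5)$-robust.
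\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi$ be a coupling of $P$ and $Q$ supported on $\Gamma$. Independently for each $w\in\mathcal W$, with $w\subset u$, set $\psi(w)=v$ with probability $\theta\pi(u,v)/P(u)$ for $v\in\mathcal V_0$, and leave $\psi(w)$ undefined with the remaining probability. Let $\mathcal G$ be the domain of $\psi$. Then (ii) holds. The expected mass sent from $u$ to $v$ is
\[
\pi_1(u,v)=\theta\,\pi(u,v)\,\frac{P(\mathcal W\cap u)}{P(u)}\,\mathbf 1_{\{v\in\mathcal V_0\}}\le\theta\pi(u,v),
\]
and $\pi_1$ has total mass at least $3\theta/5$. Write $\pi_1(u)$ and $\pi_1(v)$ for its marginals. By Bernstein's inequality, each of the inequalities
\[
|P(\mathcal G\cap u)-\pi_1(u)|\le\eta P(u),\qquad|P(\psi^{-1}v)-\pi_1(v)|\le\eta Q(v)
\]
fails with probability at most $2e^{-\eta^2/\rho}$. Fix a $\psi$ for which they all hold. This gives (i).

Put $\delta'=\delta/5$, and let $P'=e^{\pm\delta'}P$ on the new partition and $Q'=e^{\pm\delta'}Q$. Give mass $P'(w)$ to each pair $(w,\psi(w))$, and mass $\theta\pi(u,v)-\pi_1(u,v)$ to each pair $(u\setminus\mathcal G,v)$. The masses still to be coupled are
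\[
P'(u\setminus\mathcal G)-\theta P(u)+\pi_1(u)\qquad\text{and}\qquad Q'(v)-P'(\psi^{-1}v)-\theta Q(v)+\pi_1(v).
\]
They equal $(1-\theta)P(u)$ and $(1-\theta)Q(v)$, respectively, up to relative errors of at most $1.2\delta'$. They have the same total, and after normalization they are $e^{\pm\delta}P$ and $e^{\pm\delta}Q$. So they can be coupled on $\Gamma$.
\end{proof}

\medskip\noindent\textbf{Blocks.}
Put $\delta_n=20^{-n}$. We will choose integers $m_1<m_2<\cdots$ with $m_n\ge2n$ and $2\epsilon_{m_n}\le\delta_n/2$. Take a maximal sequence of consecutive cells that begins and ends with outcome $1$ and does not contain $2m_n$ consecutive outcomes $0$, and add $n$ cells at each end. The result is a \emph{block of level $n$}. Its \emph{flanks} are the next $m_n$ cells on each side, and they all have outcome $0$. Any two blocks are nested or disjoint. A block inside one of higher level avoids the end cells of the latter. The flanks of a block meet no block that is disjoint from it.

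Blocks of all levels exist. Indeed, by \eqref{eq:quasi} the orbit started at $0$ continues with any $k$ prescribed outcomes with conditional probability at least $K_0^{-k}/2$, whatever its previous outcomes. So every finite sequence of outcomes has positive frequency in $W$.

The \emph{type} $\tau$ of a block consists of its level and its sequence of outcomes. It determines the blocks of lower level inside it. We write $I$ for the interval of the block, $\Theta_\tau$ for its string of cells, and $Z,Z'$ for its flanks. Everything attached to a type is translated together with the block. Put
\[
P_\tau=\PP(\,\cdot\mid Z\Theta_\tau Z').
\]
An \emph{environment} of $\tau$ is any string of the form $FZ\Theta_\tau Z'F'$. Let $\tau$ have level $n$, and let $E\subset\Theta_\tau$ be a string on $I$. By \eqref{eq:ratio} and \eqref{eq:quasi},
\begin{gather}
\PP(E\mid\Theta)=e^{\pm\delta_n/2}P_\tau(E)\quad\text{for every environment }\Theta,\label{eq:env}\\
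\frac18\,\frac{L(E)}{L(\Theta_\tau)}\le P_\tau(E)\le8\,\frac{L(E)}{L(\Theta_\tau)}.\label{eq:PL}
\end{gather}

Let $\mathcal B$ be the event that $W$ has a block of type $\tau$ at a given position, and let $\mathcal B_N$ be the same event for the orbit started at $-N$. Then $\mathcal B_N$ is a disjoint union of environments made of cells, and $\PP(\mathcal B\triangle\mathcal B_N)\to0$ by Lemma \ref{lem:orbit}. Therefore \eqref{eq:env} and the conclusion of Lemma \ref{lem:words} also hold when we condition on $\mathcal B$.

\medskip\noindent\textbf{The induction.}
At each level $n$ we will declare finitely many types \emph{active}, in such a way that the origin lies in an active block of level $n$ with probability at least $1-2^{-n}$. The \emph{children} of a block are the maximal active blocks of lower level inside it. For each active type $\tau$ of level $n$ we will construct a partition $\mathcal P_\tau$ of $\Theta_\tau$ into tame items on $I$, called \emph{atoms}, and a relation $\Gamma_\tau\subset\mathcal P_\tau\times B^I$, with the following properties.
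\begin{enumerate}[label=(\Alph*)]
\item $\Gamma_\tau$ is $\delta_n$-robust for $(P_\tau,\nu)$.
\item Each atom determines the atoms of the children, and a pair in $\Gamma_\tau$ satisfies the relations of all the children.
\item If $n$ is odd, there are \emph{selected} atoms, of total $P_\tau$-mass at least $\theta/2$. Each is a single word, and all the words of $B^I$ related to it agree on the children.
\item If $n$ is even, there are \emph{selected} words in $B^I$, of total $\nu$-mass at least $\theta/2$. Each is related to a single atom.
\end{enumerate}

\begin{lem}\label{lem:product}
Suppose that levels $1,\dots,n$ have been constructed. Let $\Theta$ be a string of cells containing some disjoint active blocks of levels at most $n$, together with their flanks. The product of their relations is $(\delta_n/4)$-robust for the law of their atoms given $\Theta$ and the law of $Y$ on their union.
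\end{lem}

\begin{proof}
Perturb both laws by factors $e^{\pm\delta_n/4}$, and go through the blocks from left to right. On either side, the conditional law for one block, given the previous blocks, is perturbed by a factor $e^{\pm\delta_n/2}$. The unperturbed conditional law of $Y$ is $\nu$. The string $\Theta$, with the previous blocks replaced by their atoms, is an environment of the current block. So if this block has type $\tau$ and level $k\le n$, then by \eqref{eq:env} the unperturbed conditional law of its atom is $e^{\pm\delta_k/2}P_\tau$. By (A), the two perturbed conditional laws can be coupled on $\Gamma_\tau$. Doing this successively gives the required coupling.
\end{proof}

Suppose now that the levels below $n$ have been constructed, and consider a type $\tau$ of level $n$. Let $\mathcal D$ be the set of strings obtained from $\Theta_\tau$ by replacing each child with one of its atoms. These strings partition $\Theta_\tau$, and they begin and end with cells. Let $\mathcal Y$ be the set of words over $B$ on the union of the children, and write $\bar y\in\mathcal Y$ for the restriction of $y\in B^I$. By Lemma \ref{lem:product}, the product relation $\Gamma^0\subset\mathcal D\times\mathcal Y$ is $(\delta_{n-1}/4)$-robust for $(P_\tau,\nu)$. If there are no children, both sets are single points.

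Pairs of adjacent cells outside all blocks of level below $n$ have positive frequency, since long runs of outcome $0$ do. As $m_n\to\infty$, the block of level $n$ around the origin exhausts $\ZZ$. So there is a $\kappa>0$ such that, with probability tending to $1$, this block contains at least $\kappa|I|$ disjoint pairs of adjacent cells outside its children. For such a type, Lemma \ref{lem:probe} and the independence of the coordinates of $Y$ give
\begin{equation}\label{eq:gap}
P_\tau(w)\le e^{-\sigma|I|}P_\tau(D),\qquad\nu(y)\le e^{-\sigma|I|}\nu(\bar y)
\end{equation}
for all words $w\subset D\in\mathcal D$ and $y\in B^I$. Here $\sigma>0$ does not depend on $m_n$ or $\tau$.

Call $y\in B^I$ \emph{typical} if $\nu(y)=e^{\pm\sigma|I|/4}e^{-h_*|I|}$. Call a word $w\subset\Theta_\tau$ typical if it is tame and $P_\tau(w)=e^{\pm\sigma|I|/4}e^{-h_*|I|}$. We claim that, with probability tending to $1$ as $m_n\to\infty$, the type of the block around the origin is such that both sets of typical words have mass at least $4/5$.

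For $y$ this is the law of large numbers. For $w$, we use \eqref{eq:h0} and \eqref{eq:smb}. Outside a set of types and positions of vanishing total probability, they show that, given $\mathcal B$, the core word satisfies
\[
\bigl|\log\PP(w)-\log\PP(\Theta_\tau)+h_*|I|\bigr|\le\sigma|I|/5
\]
with probability at least $0.99$. Given $\mathcal B$, it is also tame with probability at least $0.9$. By \eqref{eq:PL}, a word with both properties is typical when $|I|$ is large. By \eqref{eq:env}, these words have $P_\tau$-mass at least $0.89e^{-\delta_n/2}>4/5$. This proves the claim.

We can therefore choose $m_n$ and a finite set of active types, covering the origin with probability at least $1-2^{-n}$, as follows. Each active type satisfies \eqref{eq:gap} and the claim. Moreover, it is so long that the numerical condition of Lemma \ref{lem:round} holds with
\[
\delta=\delta_{n-1}/4,\qquad\rho=e^{-\sigma|I|/2},\qquad|\mathcal U|+|\mathcal V|\le|A|^{|I|}+|B|^{|I|}.
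\]
By \eqref{eq:gap}, an element of $\mathcal D$ or $\mathcal Y$ that contains a typical word has mass at least $e^{(3\sigma/4-h_*)|I|}$. So every typical word, of either kind, has at most $\rho$ times that mass.

\emph{If $n$ is odd}, apply Lemma \ref{lem:round} to $\Gamma^0$ with $\mathcal U=\mathcal D$ and $\mathcal V=\mathcal Y$. The pieces are the words on the core, $\mathcal W$ is the set of typical ones, and $\mathcal V_0=\{\bar y:y\text{ typical}\}$. The atoms are the words of $\mathcal G$, which we declare selected, and the remainders $D\setminus\mathcal G$. The selected words are tame. By \eqref{eq:PL},
\[
\frac{L(\mathcal G\cap D)}{L(D)}\le64\,\frac{P_\tau(\mathcal G\cap D)}{P_\tau(D)}\le128\,\theta=\frac12,
\]
so the remainders are tame by Lemma \ref{lem:sub}.

\emph{If $n$ is even}, exchange the roles. Take $\mathcal U=\mathcal Y$, divided into the words of $B^I$, and let $\mathcal W$ be the set of typical ones. Take $\mathcal V=\mathcal D$, and let $\mathcal V_0$ consist of the strings that contain a typical word. The words of $\mathcal G$ are declared selected. The atoms are the elements of $\mathcal D$, and they are tame by Lemma \ref{lem:sub}.

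In both cases, let $\Gamma_\tau$ be the relation in Lemma \ref{lem:round}(iii), pulled back to $\mathcal P_\tau\times B^I$. Since $\delta/5=\delta_n$, properties (A)--(D) hold. This completes the induction.

\begin{proof}[Proof of Proposition \ref{prop:split}]
We first construct a joining. Fix $n$, and condition on the string $\Theta$ of the first $N$ cells of the orbit started at $0$. There are finitely many active types of level at most $n$. So the maximal active blocks among these levels can be recognized from $\Theta$, except within a bounded distance of its ends. By Lemma \ref{lem:product} we can couple $X$, conditioned on $\Theta$, with $Y$ so that the relations of the recognized blocks hold. Since $Y$ has law $\nu$ for every $\Theta$, it is independent of these $N$ cells.

Average the joint law of $X$, the indicator of the test sites, and $Y$ over the shifts by $1,\dots,N$, and take a weak$^*$ limit as $N\to\infty$. The orbit of $0$ eventually joins $W$. So the limit is a stationary law of a triple $(X,W,Y)$ in which $(X,W)$ has its original law and $Y$ is independent of $W$. By (B), every active block of level at most $n$ satisfies its relation. All these conditions are closed. A further limit as $n\to\infty$ gives such a triple in which every active block satisfies its relation.

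By the Borel--Cantelli lemma, a.s.\ the origin lies in the core of an active block of level $n$ for all large $n$. Let $H_n$ be the event that the origin lies in an active block of level $n$ whose atom (for odd $n$) or whose $Y$-word (for even $n$) is selected. By (C), (D) and \eqref{eq:env} conditioned on $\mathcal B$, we have $\PP(H_n)\ge\theta/8$. So $H_n$ occurs for infinitely many odd $n$ with positive probability. This event is determined by $X$. It is shift invariant, since adjacent sites a.s.\ lie in the same block at all large levels. By ergodicity it has probability one. In the same way, since $(W,Y)$ is ergodic, $H_n$ occurs a.s.\ for infinitely many even $n$.

Take a large odd $n$ for which $H_n$ occurs. The origin lies in an active block of level $n-1$, which is a child of its block of level $n$. By (C), the value $Y_0$ is determined by the type, position and atom of the latter block. These are determined by finitely many coordinates of $X$. So $(W,Y)$ is a finitary factor of $X$.

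Conversely, take such an odd $n$, and then an even $n'>n$ for which $H_{n'}$ occurs. By (D), finitely many coordinates of $(W,Y)$ determine the atom of the block of level $n'$ around the origin. By (B), this atom determines the atom at level $n$. That atom is a single word, on a core containing the origin, so it determines $X_0$. Hence $X$ is a finitary factor of $(W,Y)$, and the joining is a finitary isomorphism.
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}

We use the following form of Gabor's observation \cite[Lemma 2.1]{Ga}. Call a sequence of words $v_k$, of lengths $n_k\to\infty$, \emph{generic} for $X$ if the frequency in $v_k$ of each fixed word tends to its probability under $X$.

\begin{lem}\label{lem:gabor}
Let $Y$ be an i.i.d.\ finitary factor of $X$, and let $(v_k)$ be generic for $X$. There are sets $C_k$ of words of length $n_k$ such that $X_1^{n_k}=v_k$ a.s.\ implies $Y_1^{n_k}\in C_k$, and
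\[
\PP(Y_1^{n_k}\in C_k)\le e^{-(h(Y)-o(1))n_k}.
\]
\end{lem}

\begin{proof}
Let $p_b(r)$ be the probability that $X_{-r}^r$ forces $Y_0=b$. It increases to $p_b=\PP(Y_0=b)$ as $r\to\infty$. The sites at which $v_k$ forces the letter $b$ within radius $r$ have frequency tending to $p_b(r)$. So the probability that $Y$ takes all these forced values is $\exp\bigl(n_k(\sum_bp_b(r)\log p_b+o(1))\bigr)$. Let $r$ grow slowly with $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix an alphabet $A$ with $\log|A|>h$ and a large integer $N_0$. List all nonempty words over $A$ as $v_1,v_2,\dots$, and put $N_k=N_{k-1}+r_k|v_k|$, where $r_k=kN_{k-1}$. Define letters $x_j$, for $|j|>N_0$, by writing $r_k$ consecutive copies of $v_k$ on each of the intervals $(N_{k-1},N_k]$ and $[-N_k,-N_{k-1})$.

The source consists of two independent i.i.d.\ processes: $\zeta$, with values in $A$, and $\beta$, with values in $\{0,1\}$ and $\PP(\beta_0=1)=e^{-c/2}$. Let $z(i)$ be the zero of $\beta$ nearest to $i$, taking the left one in case of a tie, and put
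\[
X_i=\begin{cases}\zeta_i&\text{if }|i-z(i)|\le N_0,\\ x_{i-z(i)}&\text{otherwise.}\end{cases}
\]
Then $R=|z(0)|$ is a coding radius, and $\PP(R>n)=e^{-c(2n+1)/2}$. So $X$ has rate $c$.

We have $\PP(X_0\ne\zeta_0)\le e^{-cN_0}$. So for large $N_0$, Fano's inequality gives $h(X)<h$ when $\zeta$ is constant, and $h(X)>h$ when $\zeta_0$ is uniform. By the same inequality, $h(X)$ depends continuously on the law of $\zeta_0$. Choose this law so that $h(X)=h$.

With probability $(1-e^{-c/2})^2e^{-cN_k}$, the process $\beta$ vanishes at $0$ and $2N_k+1$ and equals $1$ in between. On this event $X$ contains $2r_k$ copies of $v_k$ at prescribed disjoint places, of total length $(2-o(1))N_k$. Let $Y$ be an i.i.d.\ finitary factor of $X$, and let $k\to\infty$ along a subsequence for which $(v_k)$ is generic for $X$. By Lemma \ref{lem:gabor} and the independence of $Y$ on disjoint intervals,
\[
(1-e^{-c/2})^2e^{-cN_k}\le e^{-(2h(Y)-o(1))N_k}.
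\]
Hence $h(Y)\le c/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:weak}}

Let $Y$ be i.i.d.\ and uniform on $q=100$ letters, and fix a sequence $b_1b_2\cdots$ whose prefixes are generic for $Y$. Choose $n_1<n_2<\cdots$ so that, for $i<k$, the word $w_i=b_1\cdots b_{n_i}$ occurs at most $2q^{-n_i}n_k$ times in $w_k$. Put $V_t=1$ if, for some $k$, an occurrence of $w_k$ in $Y$ ends at one of the sites $t-n_k,\dots,t-1$, and put $V_t=0$ otherwise. Our process is
\[
X=(Y,V).
\]
It has entropy $\log q$, and its first coordinate is a finitary factor map onto $Y$. The map from $Y$ to $V$ is not finitary, so the other direction needs an argument.

\begin{prop}
The process $Y$ finitarily factors onto $X$.
\end{prop}

\begin{proof}
We use Rudolph's theorem that a mixing countable-state Markov chain of finite entropy, with exponentially decaying return times, is finitarily isomorphic to an i.i.d.\ process \cite{Ru2,Sp}. We also use that countable-valued i.i.d.\ processes of equal entropy are finitarily isomorphic \cite{KS,MS}.

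Let $m_t$ be the largest $m\ge0$ with $Y_{t-m+1}^t=b_1\cdots b_m$. Let $z_t$ be the number of sites after $t$ at which $V$ is set to $1$ by occurrences ending at or before $t$. Both are a.s.\ finite. The state $\Sigma_t=(Y_t,V_t,m_t,z_t)$ is a function of $\Sigma_{t-1}$ and $Y_t$. So $\Sigma$ is a countable-state Markov chain. It is measurably isomorphic to $Y$, hence mixing and of entropy $\log q$, and $X$ consists of its first two coordinates. It remains to bound its return times.

Let $\mathcal O$ be the finite set of states with $V_t=m_t=z_t=0$. Let $\lambda_s$ be the length of the longest prefix of $b_1b_2\cdots$ that occurs in $Y$ starting at $s$, so that $\PP(\lambda_s\ge\lambda)=q^{-\lambda}$. If $t$ lies in none of the intervals $[s,s+2\lambda_s)$, then $\Sigma_t\in\mathcal O$. The probability that such an interval with $\lambda_s>n$ meets $[1,n]$ is $O(nq^{-n})$. If $[1,n]$ is covered by intervals with $\lambda_s\le n$, then Vitali's lemma gives disjoint ones with $-2n<s\le n$ and $\sum\lambda_s\ge n/6$. This has probability at most
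\[
q^{-n/12}\Bigl(1+\sum_{\lambda\ge1}q^{-\lambda/2}\Bigr)^{3n}\le(0.94)^n .
\]
Thus the return time to $\mathcal O$ has an exponential tail. Since $\mathcal O$ is finite and the chain is irreducible, so does the return time to each state. Hence $\Sigma$ is finitarily isomorphic to $Y$.
\end{proof}

\begin{prop}
The process $X$ is not finitarily Bernoulli.
\end{prop}

\begin{proof}
Consider the event that $\Sigma_0\in\mathcal O$ and $Y_1^{n_k}=w_k$. It has probability $pq^{-n_k}$, where $p=\PP(\Sigma_0\in\mathcal O)>0$. On this event $V=1$ throughout $(n_k,2n_k]$, and $X_1^{n_k}$ is a fixed word $v_k$, since only occurrences inside $w_k$ affect it.

The sequence $(v_k)$ is generic for $X$. Indeed, if $V$ is defined using only $w_1,\dots,w_j$, then it is a block factor of $Y$, and genericity follows from that of $(w_k)$. The remaining words change $V$ on a set of sites whose frequency in $v_k$, and whose probability, are at most $\sum_{i>j}2n_iq^{-n_i}$. This tends to zero as $j\to\infty$.

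Suppose that $X$ is finitarily isomorphic to an i.i.d.\ process $Y'$, necessarily of entropy $\log q$. Since $Y'$ is a finitary factor of $X$, Lemma \ref{lem:gabor} shows that on our event $Y'$ satisfies a condition on $[1,n_k]$ of probability at most $q^{-(1-o(1))n_k}$. Since $X$ is a finitary factor of $Y'$, there is a word $u$ of positive probability whose occurrence in $Y'$ forces $V=0$ at its center. So on our event $u$ does not occur in $Y'$ within $(n_k,2n_k]$. These two conditions on $Y'$ are independent, and therefore
\[
pq^{-n_k}\le q^{-(1-o(1))n_k}\bigl(1-\PP(u)\bigr)^{\lfloor n_k/|u|\rfloor}.
\]
This is false for large $k$.
\end{proof}

The two propositions prove Theorem \ref{thm:weak}.

\section*{Open Problems}
\begin{enumerate}
\item Is every process $X$ of rate $c=2h(X)$ finitarily Bernoulli?
\item Can the finitarily Bernoulli processes be characterized, among the processes of positive rate, by inequalities between the probabilities of their words? By the proof of Theorem \ref{thm:weak}, such inequalities would have to involve typical and atypical stretches together.
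\item Is a finitary factor of an i.i.d.\ field on $\ZZ^d$ finitarily Bernoulli whenever $\PP(R>n)\le Ce^{-cn^d}$ with $c$ greater than $2^d$ times its entropy?
\end{enumerate}

\end{document}
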